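\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\spanc}{span}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}{Claim}

\begin{document}
\title[Initial regularity for CR mappings]{Initial regularity in the smooth\\ reflection principle for CR mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $k$-nondegenerate CR map between smooth generic submanifolds, with minimal source, is shown to be smooth as soon as it is of class $C^s$ with $s>k/2$. A companion statement for degenerate maps shows that about $(N')^{1/(N-1)}$ derivatives, instead of $N'-N+1$, make a CR map between strictly pseudoconvex hypersurfaces of $\C^N$ and $\C^{N'}$ smooth on a dense open set. Conversely, we construct proper holomorphic maps of balls which have about $(N')^{1/N}$ derivatives up to the boundary and are nowhere smooth there. Thus no finite regularity independent of the codimension implies smoothness or rationality. For $N'\geq 2N$ we also show that no finite regularity implies smoothness at every point.
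\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $M\subset\C^N$ and $M'\subset\C^{N'}$ be smooth generic submanifolds of real codimensions $d$ and $d'$, and put $n=N-d$. Smooth means $C^\infty$, and $C^s$ is the usual H\"older class when $s$ is not an integer. We fix $p_0\in M$, a basis $L_1,\dots,L_n$ of the $(0,1)$ vector fields tangent to $M$ near $p_0$, and local defining functions $\rho$ of $M$ and $\rho'=(\rho'_1,\dots,\rho'_{d'})$ of $M'$.

A continuous CR map $H:M\to M'$ \emph{extends to a wedge} at $p_0$ if it is the continuous boundary value of a holomorphic map on $\{Z\in U:\rho(Z)\in\Gamma\}$, for a neighbourhood $U$ of $p_0$ and an open convex cone $\Gamma\subset\R^d$. Tumanov's theorem makes this automatic when $M$ is minimal at $p_0$, for instance when $M$ is a strictly pseudoconvex hypersurface (see \cite{BER}). Hypersurfaces are always taken in dimension at least $2$.

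The following notion is due to Lamel \cite{La}, who states it for maps of class $C^k$. Lemma~\ref{L:weights} below shows that half as many derivatives suffice to make the functions in it continuous.

\begin{defin}
Suppose that $H$ extends to a wedge and is of class $C^s$ with $s>k/2$. Set $B_{l\alpha}=L^\alpha[\rho'_{l,Z'}(H)]$, where $\rho'_{l,Z'}$ is the complex gradient, and
\[
E_k(p)=\spanc_\C\{B_{l\alpha}(p):|\alpha|\leq k,\ 1\leq l\leq d'\}\subset\C^{N'}.
\]
The map is $k$-nondegenerate at $p$ if $k$ is the least integer with $E_k(p)=\C^{N'}$.
\end{defin}

We write $E_k(p)^\perp\subset T^{1,0}_{H(p)}M'$ for the annihilator of $E_k(p)$ under the bilinear pairing $B\cdot\xi=\sum B_j\xi_j$. The main theorem of \cite{La} says that a $k$-nondegenerate map of class $C^k$ which extends to a wedge is smooth. Our first result halves the regularity assumption, and it also covers degenerate maps.

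\begin{thm}\label{T:main}
Let $k\geq1$ and $s>k/2$, and let $H:M\to M'$ be a CR map of class $C^s$ which extends to a wedge at $p_0$. Assume one of the following.
\begin{enumerate}
\item[(i)] $E_k(p_0)=\C^{N'}$.
\item[(ii)] $M$ is a strictly pseudoconvex hypersurface, $M'$ is a hypersurface whose Levi form is nondegenerate on $E_k(p_0)^\perp$, $\dim E_k$ is constant near $p_0$, and
\begin{equation}\label{E:defect}
\dim E_k(p_0)-\dim E_{k-1}(p_0)<\binom{n+k-1}{k}.
\end{equation}
\end{enumerate}
Then $H$ is smooth near $p_0$.
\end{thm}

The right side of \eqref{E:defect} counts the multiindices of length $k$. So \eqref{E:defect} asks for just one linear relation of order $k$, and such a relation can be forced by counting dimensions.

\begin{cor}\label{C:dense}
Let $M\subset\C^N$ and $M'\subset\C^{N'}$ be smooth strictly pseudoconvex hypersurfaces, and suppose that
\[
N'\leq\binom{N-1+k}{k},\qquad s>\frac k2 .
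\]
Then every CR map $M\to M'$ of class $C^s$ is smooth on a dense open subset of $M$. Every proper holomorphic map $\B^N\to\B^{N'}$ of unit balls which is $C^s$ up to an open piece of the boundary is rational.
\end{cor}

For example, $C^{1+\eps}$ is enough when $N'\leq N(N+1)/2$. One would like a single exponent to work in all codimensions. For balls this is a well-known question (see \cite{Hu99,HJX}). The answer is negative.

\begin{thm}\label{T:rough}
For every $N\geq2$ there is a constant $C_N$ with the following property. If $s>1$ is not an integer and $N'\geq C_Ns^N$, then there is a proper holomorphic map $F:\B^N\to\B^{N'}$, of class $C^s$ on the closed ball, whose restriction to the sphere is not of class $C^{s'}$ near any point for any $s'>s$. In particular, $F$ is not rational.
\end{thm}

One would also like to replace the dense open set in Corollary~\ref{C:dense} by all of $M$. This fails too, even for fixed dimensions and arbitrarily high initial regularity.

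\begin{thm}\label{T:point}
Let $N\geq2$, $N'\geq2N$ and $k\geq1$. There are a compact smooth strictly convex hypersurface $M'\subset\C^{N'}$ and a CR embedding $\partial\B^N\to M'$ of class $C^k$ which is smooth away from one point and is not $C^{k+1}$ near that point.
\end{thm}

In particular, the constant rank assumption in Theorem~\ref{T:main}(ii) cannot be dropped.

Let $s(N,N')$ be the infimum of the exponents $s$ for which the first conclusion of Corollary~\ref{C:dense} holds for all smooth strictly pseudoconvex $M$ and $M'$. For fixed $N$ and large $N'$, our results give
\[
c\,(N')^{1/N}\leq s(N,N')\leq C\,(N')^{1/(N-1)},
\]
with $c,C>0$ depending only on $N$. The same bounds hold for the regularity that forces rationality of maps of balls. We have not closed the gap between the two powers, and we do not know whether $2N$ is optimal in Theorem~\ref{T:point}.

Here is how this compares with earlier work. Forstneri\v c \cite{Fo89} proved that a CR map of class $C^{N'-N+1}$ from a connected open piece of a sphere into a sphere is rational. Under the same regularity, Huang \cite{Hu94} obtained analyticity on a dense open set for maps between real-analytic strictly pseudoconvex hypersurfaces. Berhanu and Xiao \cite{BX} proved the smooth counterpart, and they extended the theorem of \cite{La} to abstract CR sources, which we do not consider. More general targets are treated in \cite{LM,KLX,GL}. For degenerate maps, the arguments of \cite{BX,LM} need the spaces $E_k$, or their analogues, to stop growing, and this leads to a bound linear in $N'$. For balls in low codimension, less was known to suffice: $C^2$ if $N'<2N-1$ (Huang \cite{Hu99}), and $C^3$ if $N'\leq N(N+1)/2$ (Huang, Ji and Xu \cite{HJX}). The latter result is the closest precursor of Corollary~\ref{C:dense}. For strictly pseudoconvex hypersurfaces with $N=N'$, continuity suffices \cite{PT}.

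In the other direction, proper maps of balls which are continuous but not smooth on the boundary were constructed with peak functions; see L\o w \cite{Lo}, Forstneri\v c \cite{Fo86}, Dor \cite{Do} and Hakim \cite{Ha}. We know of no earlier nonrational example of class $C^1$ with $N\geq2$. Theorem~\ref{T:point} may be compared with the theorem of Pinchuk and Sukhov \cite{PS} that $C^\infty$ CR maps between real-analytic strictly pseudoconvex hypersurfaces are everywhere analytic if $N'<2N$.

Several ideas in the proofs are borrowed. The almost holomorphic set-up follows \cite{La}, and the doubling of regularity in complex tangential directions goes back to Stein \cite{St}. The proof of Theorem~\ref{T:rough} combines the addition of peak functions in orthogonal directions \cite{Lo,Fo86} with an iteration in the style of Nash \cite{Na} and K\"all\'en \cite{Ka}. Each step writes a defect approximately as a sum of squared moduli of polynomials, as Catlin and D'Angelo \cite{CD} do exactly.

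Sections~\ref{S:bv} and~\ref{S:poly} contain the tools. Theorem~\ref{T:main} and its corollary are proved in Section~\ref{S:main}, and the examples are built in Sections~\ref{S:rough} and~\ref{S:point}.

\section{Boundary values of tangential derivatives}\label{S:bv}

Let $H$ extend to a wedge at $p_0=0$. Choose coordinates $(z,w)\in\C^n\times\C^d$ in which $M$ is given by $w=x+i\varphi(z,x)$, with $\varphi(0)=0$ and $d\varphi(0)=0$. We use $p=(z,x)$ as coordinates on $M$ and take the commuting basis $L_j=\partial_{\bar z_j}+\sum_la_{jl}\partial_{x_l}$.

A function of $(p,y)$, $y\in\R^d$, is \emph{flat} if each of its derivatives is $O(|y|^m)$ for every $m$. We call $f$ \emph{almost holomorphic} if all the functions $(\partial_{x_l}+i\partial_{y_l})f$ are flat. Extend $(z,x+i\varphi)$ almost holomorphically to a local diffeomorphism $\Psi(p,y)$ with first component $z$. Extend the coefficients of $L_j$ and $\bar L_j$ in the same way, obtaining vector fields $\Lambda_j$ and $\Lambda_j'$. For $y$ in a suitable open convex cone $\Gamma$ we can set
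\[
h=H\circ\Psi,\qquad h_\alpha=(\Lambda')^\alpha h .
\]
All estimates are meant for small $(p,y)$, after replacing $\Gamma$ by a smaller cone if necessary.

By Cauchy's estimates, each derivative of $H$ grows at most like a power of $1/|y|$. Also $\Lambda_j\Psi$ is flat, because it is smooth, almost holomorphic, and zero for $y=0$. Hence the $h_\alpha$ are almost holomorphic and the $\Lambda_jh$ are flat.

We shall use a standard fact, together with its version for lacunary sums. For $\mu>0$, $\mu\notin\Z$,
\begin{equation}\label{E:holder}
\|g_t\|_{C^j}=O(t^{\mu-j})\ \text{ for all }j\geq0\quad\Longrightarrow\quad\int_0^{r}g_t\,\frac{dt}t\in C^\mu .
\end{equation}

\begin{lem}\label{L:disc}
Let $f$ and finitely many $f_j$ be almost holomorphic functions of $\tau=t+i\delta$ in the half disc $|\tau|<r$, $\delta>0$, continuous on its closure. Let the $b_j$ be smooth on $[-r,r]$, and let $0<\mu<m$ with $m\in\Z$.
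\begin{enumerate}
\item[(a)] If $|f(t)|\leq(\eps+|t|)^\mu$ with $\eps\geq0$, then $f(i\delta)=O((\eps+\delta)^\mu)$.
\item[(b)] If $f(t)=\sum b_j(t)\overline{f_j(t)}+O(|t|^\mu)$, then $\partial_t^mf(i\delta)=O(\delta^{\mu-m})$.
\item[(c)] If $\mu\notin\Z$ and $\partial_t^mf(t+i\delta)=O(\delta^{\mu-m})$ for all large $m$, then $f|_\R$ is $C^\mu$ near $0$.
\end{enumerate}
The conclusions are uniform for families satisfying the hypotheses uniformly.
\end{lem}

\begin{proof}
Apply the Cauchy--Green formula to $f(\tau)(2i\delta)^m(\tau+i\delta)^{-m}$. The arc and the area term contribute $O(\delta^m)$, so
\[
|f(i\delta)|\leq C\int_{-r}^r\frac{\delta^m|f(t)|}{(|t|+\delta)^{m+1}}\,dt+C\delta^m .
\]
This gives (a). Next, $\bar\partial f$ extended by zero is smooth near $0$, and so is its Cauchy transform. Therefore
\[
\partial_t^mf(i\delta)=\frac{m!}{2\pi i}\int_{-r}^r\frac{f(t)\,dt}{(t-i\delta)^{m+1}}+O(1).
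\]
Each $b_j\bar f_j$ extends almost holomorphically to the lower half disc, where the kernel has no pole. By Stokes' formula it contributes $O(1)$. The remainder contributes $O(\delta^{\mu-m})$, which proves (b). Finally, by Taylor's formula in $\delta$, $f(t)$ is a smooth function plus a multiple of $\int_0^{r/2}\delta^{m-1}\partial_\delta^mf\,d\delta$. Since $\partial_\delta^mf-i^m\partial_t^mf$ is flat, (c) follows from \eqref{E:holder}.
\end{proof}

Give a smooth vector field in $(p,y)$ \emph{weight} $1/2$ if along $y=0$ it is a combination of the $L_j$ and $\bar L_j$, and weight $1$ otherwise. A differential operator has weight at most $\mu\in\frac12\Z$ if it is a sum of products of smooth functions and of vector fields whose weights total at most $\mu$.

\begin{lem}\label{L:weights}
Let $\sigma>0$, $2\sigma\notin\Z$, and suppose that $H|_M$ is of class $C^\sigma$ in $x$, uniformly in $z$. Let $X$ have weight at most $\mu$. If $\mu>\sigma$, then $Xh=O(|y|^{\sigma-\mu})$. If $\mu<\sigma$, then $Xh$ is continuous up to $y=0$, with boundary value in $C^{\sigma-\mu}(M)$. Moreover, there are smooth CR maps $H_\eps:M\to\C^{N'}$ near $0$ such that $\bar L^\alpha H_\eps\to h_\alpha|_{y=0}$ uniformly for $|\alpha|<2\sigma$.
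\end{lem}

\begin{proof}
Fix $(z,x)$. The slice of $M$ over $z$ is maximally totally real in $\C^d$. So there is a holomorphic polynomial $P(w)$ of degree less than $\sigma$, with uniformly bounded coefficients, such that $H-P=O(|x'-x|^\sigma)$ at the points $(z,x')$ of $M$. Apply Lemma~\ref{L:disc}(a) on the half discs $(z,x'+te,\delta e)$, with $e\in\Gamma$ a unit vector. It gives
\[
(H-P)(\Psi(z,x',y'))=O\big((|x'-x|+|y'|)^\sigma\big).
\]
Cauchy's estimates in $w$ now yield $(\partial_w^\beta H)\circ\Psi=O(|y|^{\sigma-|\beta|})$ for $|\beta|>\sigma$.

Fix $e\in\Gamma$, $v=(0,ie)$ and an integer $m>\sigma$, and put $f_t(Z)=\partial_t^mH(Z+tv)$. For small $r$, Taylor's formula reads
\begin{equation}\label{E:rep}
H=\tilde H+\frac{(-1)^m}{(m-1)!}\int_0^rt^{m-1}f_t\,dt ,
\end{equation}
with $\tilde H$ holomorphic near $0$. Let $Z=\Psi(p,y)$ with $y\in\Gamma\cup\{0\}$, and let $\lambda=|y|+t$. Consider the points
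\[
Z+c(\sqrt\lambda\,\xi+\lambda\xi'),\qquad \xi\in T_p^cM,\quad\xi'\in\{0\}\times\C^d,\quad|\xi|,|\xi'|<1.
\]
On this set $\rho(\cdot+tv)$ varies by $O(c\lambda)$. For small $c$, its translate by $tv$ therefore lies in the wedge, at distance comparable to $\lambda$ from $M$. Thus $f_t$ is holomorphic and $O(\lambda^{\sigma-m})$ on the set.

In the coordinates $(\xi,\xi')$, a vector field multiplied by $\lambda$ has coefficients bounded in every $C^j$. For a field of weight $1/2$ the factor $\sqrt\lambda$ suffices, since its component transverse to $T^c_pM$ is $O(\sqrt\lambda)$ on the set. Cauchy's estimates give
\[
X(f_t\circ\Psi)=O\big((|y|+t)^{\sigma-m-\mu}\big).
\]
Insert this in \eqref{E:rep}. For $\mu>\sigma$ we get the stated bound. For $\mu<\sigma$, use dominated convergence and \eqref{E:holder}, noting that each further derivative adds at most $1$ to the weight. Finally, take $H_\eps=H(\cdot+\eps v)|_M$. This replaces $f_t$ by $f_{t+\eps}$, and dominated convergence applies again.
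\end{proof}

The approximation justifies the chain and product rules for $L^\alpha$ when $|\alpha|<2\sigma$. In particular, for smooth $\Phi$ the distribution $L^\alpha[\Phi(H)]$ is a universal linear combination of the continuous functions
\begin{equation}\label{E:chain}
(\partial_{\bar Z'}^\beta\Phi)(H)\,\overline{h_{\gamma_1}}\cdots\overline{h_{\gamma_j}},\qquad j=|\beta|,\quad\gamma_i\neq0,\quad\gamma_1+\dots+\gamma_j=\alpha,
\end{equation}
where each $h_{\gamma_i}$ stands for one of its components. The spaces $E_k$ are thus defined, and the usual computation shows that they do not depend on $\rho'$ or on the basis $L_j$.

\section{Polynomials on the sphere}\label{S:poly}

Let $S=\partial\B^N$ and $n=N-1$. Write $dp$ for normalized surface measure, $\br{\cdot,\cdot}$ for Hermitian products, and $\varrho(z,p)=|1-\br{z,p}|$. Here and in Section~\ref{S:rough}, \emph{constants $C$ depend only on $N$}.

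We recall from \cite[Chapters 1, 3, 5]{Ru} that $\sqrt\varrho$ is a metric on $S$ and that $\{p:\varrho(z,p)<r\}$ has measure comparable to $r^N$ for $r\leq2$. Also, $\binom{j+n}n\br{z,p}^j$ is the kernel of the orthogonal projection onto homogeneous holomorphic polynomials of degree $j$. For an integer $m\geq1$ put $\omega(z,p)=1+m\varrho(z,p)$. Then
\begin{equation}\label{E:omega}
\omega(z,\zeta)\leq2\,\omega(z,p)\,\omega(p,\zeta),\qquad\int_S\omega(z,p)^{-N-1}dp\leq Cm^{-N}.
\end{equation}
By the maximum principle on lines, a holomorphic polynomial map $P$ of degree at most $D$ satisfies
\begin{equation}\label{E:growth}
|P(z)|\leq\max(1,|z|)^D\sup_S|P|.
\end{equation}

\begin{lem}\label{L:taylor}
For $p\in S$ and an integer $J\geq1$ there is a linear operator $T_p^J$, taking polynomial maps to polynomial maps of degree less than $2J$, such that
\[
|P(z)-T_p^JP(z)|\leq\Big(\frac{100\,D\varrho(z,p)}J\Big)^J\sup_S|P|,\qquad z\in S,\quad\deg P\leq D.
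\]
\end{lem}

\begin{proof}
Assume $p=(1,0)$ and $\sup_S|P|=1$. Write $z=(z_1,z')$ and
\[
f(\lambda)=P(1+\lambda^2(z_1-1),\lambda z')=\sum_i f_i(z)\lambda^i,\qquad T_p^JP=\sum_{i<2J}f_i .
\]
Put $\varrho=\varrho(z,p)$, which we may take to be positive. Since $|z'|^2\leq2\varrho$, the argument of $P$ has norm at most $1+2|\lambda|^2\varrho$. So $|f(\lambda)|\leq\exp(2D\varrho|\lambda|^2)$. With $u=D\varrho/J$, Cauchy's estimate on $|\lambda|^2=1/u$ gives $|f_i|\leq e^{2J}u^{i/2}$. If $u\leq1/4$, the terms with $i\geq2J$ total at most $2e^{2J}u^J$. If $u>1/4$, then $1+\sum_{i<2J}|f_i|\leq3e^{2J}(4u)^J$. Both bounds are at most $(100u)^J$.
\end{proof}

\begin{lem}\label{L:kernels}
Let $\ell,m\geq1$ be integers and $D=4\ell m$. There are polynomials $\theta(z,p)$ and $\psi(z,p)$ in $\br{z,p}$, containing only powers in $[2D,3D]$ and $[D,5D]$ respectively, with the following properties on $S$.
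\begin{enumerate}
\item[(a)] $\theta(z,z)=1$, $|\theta|\leq C^\ell\omega^{-4\ell}$ and $|\psi|\leq C^\ell m^N\omega^{-4\ell}$.
\item[(b)] $\int f(p)\psi(z,p)\,dp=f(z)$ for every holomorphic polynomial $f$ whose monomials have degrees in $[2D,4D]$.
\item[(c)] $\kappa=\int|\psi(z,p)|^2dp$ is independent of $z$, and $C^{-1}m^N\leq\kappa\leq C^\ell m^N$.
\end{enumerate}
\end{lem}

\begin{proof}
With $\tau=\br{z,p}$, set
\[
\phi=\Big(\frac1m\sum_{j=0}^{m-1}\tau^j\Big)^{4\ell},\qquad\theta=\tau^{2D}\phi,\qquad\chi=\phi\sum_{j=D+n}^{4D+n}\tau^j,\qquad\psi=\frac1{n!}\frac{d^n\chi}{d\tau^n}.
\]
For $|\tau|\leq1+1/m$ we have $|\phi|\leq C^\ell(1+m|1-\tau|)^{-4\ell}$ and $|\chi|\leq C^\ell m|\phi|$. Cauchy's estimate on circles of radius $1/m$ gives (a). The coefficients $\chi_j$ of $\chi$ lie in $[0,1]$, vanish for $j-n\notin[D,5D]$, and equal $1$ for $j-n\in[2D,4D]$. Since $\psi=\sum\binom{j+n}n\chi_{j+n}\tau^j$, we get (b) and $\kappa=\sum\binom{j+n}n\chi_{j+n}^2$. This gives (c).
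\end{proof}

\section{Proof of Theorem~\ref{T:main} and Corollary~\ref{C:dense}}\label{S:main}

We keep the notation of Section~\ref{S:bv}. Decreasing $s$, assume $2s\notin\Z$, and put
\[
\eta=\min(1/2,\,s-k/2),\qquad\eta'=2^{-k-1}\eta .
\]
Suppose that $H$ is $C^\sigma$ near $p_0$, where $\sigma\geq s$ and $2\sigma\notin\Z$. We shall prove that, for $e\in\Gamma$ and all large $m$,
\begin{equation}\label{E:goal}
(e\cdot\partial_x)^mh(p,\delta e)=O(\delta^{\sigma+\eta'-m})
\end{equation}
uniformly for $p$ near $p_0$.

This implies the theorem. Indeed, let $\sigma<\sigma'<\sigma+\eta'$ with $2\sigma'\notin\Z$. By Lemma~\ref{L:disc}(c), $H$ is uniformly $C^{\sigma'}$ along the lines in $x$-space parallel to any of $d$ independent vectors of $\Gamma$. Separate H\"older regularity of noninteger order implies joint regularity (Bernstein's theorem, see \cite{Kr}). So $H$ is $C^{\sigma'}$ in $x$, uniformly in $z$, and by Lemma~\ref{L:weights} it is $C^{\sigma'}$ on $M$ near $p_0$. The hypotheses of the theorem hold at all points of a fixed neighbourhood of $p_0$, since the $B_{l\alpha}$ are continuous. As $\eta'$ does not depend on $\sigma$, iteration at each of these points shows that $H$ is smooth there.

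To prove \eqref{E:goal}, fix $p=(z,x)$ and restrict the $h_\gamma$, $|\gamma|\leq k$, to the half disc $t+i\delta\mapsto(z,x+te,\delta e)$. By Lemma~\ref{L:weights},
\[
h_\gamma=P_\gamma+r_\gamma,\qquad r_\gamma(t)=O(|t|^{\sigma-|\gamma|/2})\quad(t\in\R),
\]
where $P_\gamma$ is a polynomial in $t+i\delta$ of degree less than $\sigma$, and $r_\gamma$ is almost holomorphic. All bounds are uniform in $p$. Let $m>\sigma+1$.

\begin{cl}\label{cl:tan}
For $|\alpha|\leq k$ and all $l$, we have $B_{l\alpha}(p)\cdot(e\cdot\partial_x)^mh(p,\delta e)=O(\delta^{\sigma+\eta-m})$.
\end{cl}

\begin{proof}
Write out $L^\alpha[\rho'_l(H)]=0$ by \eqref{E:chain}, and expand to first order in the $r_\gamma$ and $\bar r_\gamma$. Every term of the remainder is bounded by a multiple of some $|r_\gamma||r_{\gamma'}|$ with $|\gamma|+|\gamma'|\leq k$. Hence, for real $t$,
\[
0=b(t)+B(t)\cdot r_0(t)+\sum_{|\gamma|\leq k}b_\gamma(t)\cdot\overline{r_\gamma(t)}+O(|t|^{2\sigma-k/2}).
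\]
Here $b$, $B$ and $b_\gamma$ are smooth, and $B(0)=B_{l\alpha}(p)$. Replacing $B(t)$ by $B(0)$ costs $O(|t|^{\sigma+1})$. Now apply Lemma~\ref{L:disc}(b) with $\mu=\sigma+\eta$.
\end{proof}

In case (i), this proves \eqref{E:goal}. Assume from now on that (ii) holds. We take $e=1$, drop the index $l$, and write
\[
\Lev_p(\xi,\nu)=\sum_{i,j}\rho'_{Z'_i\bar Z'_j}(H(p))\,\xi_i\bar\nu_j.
\]
Choose a basis $(B_\alpha(p_0))_{\alpha\in I}$ of $E_k(p_0)$ which extends a basis of $E_{k-1}(p_0)$ taken from the $B_\alpha(p_0)$ with $|\alpha|<k$. By \eqref{E:defect}, some $\alpha^0$ of length $k$ is not in $I$. Since the rank is constant, near $p_0$ there is a unique relation
\[
\sum_\alpha c_\alpha(p)B_\alpha(p)=0,\qquad c_{\alpha^0}=1,\qquad c_\alpha=0\ \text{ for }\alpha\notin I\cup\{\alpha^0\}.
\]
For an arbitrary array of vectors $A=(A_\alpha)$ near $(B_\alpha(p_0))$, choose a basis $\nu_j(A)$ of the annihilator of $(A_\alpha)_{\alpha\in I}$ depending smoothly on $A$. Taking $A=(B_\alpha(p))$ gives a basis $\nu_j(p)$ of $E_k(p)^\perp$. The functions $c_\alpha$, $\nu_j$ and $\Lev$ are of class $C^\eta$ in $p$.

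\begin{cl}\label{cl:nor}
For every $j$, we have $\Lev_p(\partial_x^{m+k}h(p,\delta),\nu_j(p))=O(\delta^{\sigma+\eta'-m-k})$.
\end{cl}

The two claims together give \eqref{E:goal}. Indeed, the assumption on the Levi form of $M'$ says that
\[
\xi\mapsto\big((B_\alpha(p)\cdot\xi)_{\alpha\in I},\ (\Lev_p(\xi,\nu_j(p)))_j\big)
\]
is invertible at $p_0$, so it has a uniformly bounded inverse nearby.

\begin{proof}[Proof of Claim~\ref{cl:nor}]
We first linearize the relation. The smooth function $\Theta(A)=A_{\alpha^0}\cdot\nu_j(A)$ vanishes at $A=(B_\alpha(p))$ for all $p$. Differentiating the identities $A_\alpha\cdot\nu_j(A)=0$, $\alpha\in I$, shows that its differential there is $\dot A\mapsto\sum c_\alpha(p)\dot A_\alpha\cdot\nu_j(p)$. By \eqref{E:chain}, derivatives of $H$ of order $k$ enter the $B_\alpha$ only through the term $\rho'_{Z'\bar Z'}(H)\overline{h_\alpha}$ of $B_\alpha$, $|\alpha|=k$. Expanding $\bar\Theta=0$ along our line therefore gives
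\[
\sum_{|\alpha|=k}\overline{c_\alpha(p)}\,\Lev_p(r_\alpha(t),\nu_j(p))=b(t)+O(|t|^{\sigma-k/2+\eta})
\]
with $b$ smooth. The error comes from the $r_\gamma$ with $|\gamma|<k$, from freezing coefficients at $t=0$, and from quadratic terms of size $O(|t|^{2\sigma-k})$. Put $a=\sigma-m-k/2$. Lemma~\ref{L:disc}(b) gives
\begin{equation}\label{E:lin}
\sum_{|\alpha|=k}\overline{c_\alpha(p)}\,\Lev_p(\partial_x^mh_\alpha(p,\delta),\nu_j(p))=O(\delta^{a+\eta}).
\end{equation}

Now fix $p$ and $\delta$, and set
\[
g(q)=\Lev_p(h(q,\delta),\nu_j(p))\quad(q\in M),\qquad Q(\xi)=\sum_{|\alpha|=k}\overline{c_\alpha(p)}\,\xi^\alpha .
\]
The differences $L_i-\Lambda_i$ and $\bar L_i-\Lambda_i'$ are $y$ times smooth vector fields, and $\Lambda_ih$ is flat. So for an operator $X$ on $M$ of weight at most $\mu>\sigma$, Lemma~\ref{L:weights} gives
\begin{equation}\label{E:apriori}
Xg=O(\delta^{\sigma-\mu}),\qquad XL_ig=O(\delta^{\sigma-\mu}).
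\end{equation}
A commutator of vector fields has weight at most $1$, so in the same way
\[
\partial_x^mh_\alpha-\bar L^\alpha\partial_x^mh=O(\delta^{a+1/2}),\qquad|\alpha|=k .
\]
Use \eqref{E:lin} at a point $q$, and replace $c_\alpha$, $\nu_j$ and $\Lev$ by their values at $p$. Since $\partial_x^mh_\alpha=O(\delta^a)$, we obtain
\begin{equation}\label{E:small}
Q(\bar L)\partial_x^mg(q)=O(\delta^{a+\eta/2})\qquad\text{for }|q-p|\leq\sqrt\delta .
\end{equation}

We may differentiate this estimate at the price of halving the gain. Let $Y$ be $\real L_i$ or $\imag L_i$. Suppose that $u=O(\delta^{b+\vartheta})$ with $\vartheta>0$, and $Y^2u=O(\delta^{b-1})$, on a ball of radius comparable to $\sqrt\delta$. Taylor's formula along $Y$, with step a small multiple of $\delta^{(1+\vartheta)/2}$, gives $Yu=O(\delta^{b-1/2+\vartheta/2})$ on the ball of half the radius. Starting from \eqref{E:small} and using \eqref{E:apriori}, after $k$ steps we have
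\begin{equation}\label{E:diff}
L^\gamma Q(\bar L)\partial_x^mg(p)=O(\delta^{\sigma-m-k+\eta'}),\qquad|\gamma|=k .
\end{equation}

Finally, $[L_i,\bar L_l]=\lambda_{il}\partial_x$, and the matrix $\lambda$ is invertible because $M$ is strictly pseudoconvex. Move the factors $L_i$ in \eqref{E:diff} to the right. A term in which some $L_i$ reaches $g$, or a coefficient is differentiated, or a commutator with $\partial_x$ is formed, is $O(\delta^{\sigma-m-k+1/2})$ by \eqref{E:apriori}. The other terms add up to
\[
\big[(\lambda(p)\partial_\xi)^\gamma Q\big]\,\partial_x^{m+k}g(p).
\]
The polynomial $Q$ is homogeneous of degree $k$ and has a coefficient equal to $1$. Hence, for some $\gamma$, the number in brackets is bounded away from zero, uniformly in $p$. This proves the claim and Theorem~\ref{T:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:dense}]
The functions $\dim E_j$, $j\leq k$, are bounded, integer valued and lower semicontinuous. So they are locally constant on a dense open set. Let $p_0$ belong to it. If \eqref{E:defect} holds with some $j$, $1\leq j\leq k$, in place of $k$, apply Theorem~\ref{T:main}(ii) with that $j$. Otherwise
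\[
\dim E_k(p_0)=\sum_{j=0}^k\binom{n+j-1}j=\binom{n+k}k\geq N',
\]
and Theorem~\ref{T:main}(i) applies. The statement about balls now follows from the theorem of \cite{Fo89} quoted in the introduction.
\end{proof}

\section{Proof of Theorem~\ref{T:rough}}\label{S:rough}

The map will be a lacunary sum of polynomial maps. Each summand removes most of the defect $1-|F|^2$ left by the earlier ones. Near each point of $S$ it is almost orthogonal to their sum, which allows us to use the same target space at every step.

Let $\ell$ be the least integer with $\ell\geq\max(12s,N+1)$. Let $R\geq4000$ be an integer, to be chosen in terms of $N$ alone. The constants $C$ do not depend on $R$, $\ell$ or $N'$. For $q\geq0$ put
\[
m_q=R^q,\quad D_q=4\ell m_q,\quad\omega_q=1+m_q\varrho,\quad\delta_q=R^{-2sq},\quad\eps=R^{-\ell/3}.
\]

\begin{cl}\label{cl:step}
For suitable $R$ and all $N'\geq CR^{2N}\ell^N$, there are polynomial maps $G_q:\C^N\to\C^{N'}$ and polynomials $K_q(z,\zeta)$, of degree at most $D_q$ in each of $z$ and $\bar\zeta$, such that the following holds on $S$, with $F_q=\sum_{r<q}G_r$.
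\begin{enumerate}
\item[(a)] $1-|F_q(z)|^2=\delta_q+\real K_q(z,z)$, and $|K_q(z,\zeta)|\leq\eps\delta_q\,\omega_q(z,\zeta)^\ell$.
\item[(b)] The monomials of $G_q$ have degrees in $[D_q,5D_q]$, and $\frac12\delta_q^{1/2}\leq|G_q|\leq C^\ell\delta_q^{1/2}$.
\end{enumerate}
\end{cl}

\begin{proof}
Start with $F_0=0$ and $K_0=0$. Assume (a) for $q$ and (b) for all smaller indices. We drop the index $q$ and put $\delta'=\delta-\delta_{q+1}\in[\delta/2,\delta]$.

\emph{Step 1: a correction with values in $L^2(S)$.}
With the kernels of Lemma~\ref{L:kernels}, define
\[
b(z,p)=\tfrac12(\kappa/\delta')^{1/2}K(z,p)\theta(z,p),\qquad a(z,p)=(\delta'/\kappa)^{1/2}\psi(z,p)+b(z,p).
\]
The monomials of $a$ have degrees in $[D,5D]$ in each of $z$ and $\bar p$, and those of $b$ have degrees in $[2D,4D]$. Moreover,
\begin{equation}\label{E:abound}
|a|+\eps^{-1}|b|\leq C^\ell\delta^{1/2}m^{N/2}\omega^{-3\ell}.
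\end{equation}
Put
\[
A(z,\zeta)=\int a(z,p)\overline{a(\zeta,p)}\,dp,\qquad Q(z,\zeta)=\int b(z,p)\overline{b(\zeta,p)}\,dp.
\]
Lemma~\ref{L:kernels}(b), applied to $p\mapsto\overline{K(z,p)\theta(z,p)}$, shows that $\int K\theta\bar\psi\,dp=K(z,z)$. Together with \eqref{E:omega} and \eqref{E:abound}, this gives
\begin{equation}\label{E:square}
A(z,z)=\delta'+\real K(z,z)+Q(z,z),\qquad|Q(z,\zeta)|\leq C^\ell\eps^2\delta .
\end{equation}

\emph{Step 2: localization.}
Choose a maximal set of points $p_i\in S$ with $\varrho(p_i,p_j)\geq1/m$ for $i\neq j$. Partition $S$ into measurable sets $\Omega_i$ on which $\varrho(\cdot,p_i)\leq1/m$. By comparing measures, at most $Ct^N$ of the $p_i$ satisfy $\omega(z,p_i)\leq t$. Hence
\begin{equation}\label{E:sum}
\sum_i\omega(z,p_i)^{-N-1}\leq C .
\end{equation}
Let $a_i(z)\in L^2(\Omega_i)$ be the restriction of $a(z,\cdot)$. Let $\pi_i$ be the orthogonal projection of $L^2(\Omega_i)$ onto the space $V_i$ of polynomials in $\bar p$ of degree less than $2R\ell$. Then $\dim V_i\leq(2R\ell)^N$, and
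\begin{equation}\label{E:ai}
\|a_i(z)\|\leq C^\ell\delta^{1/2}\omega(z,p_i)^{-3\ell},\qquad\|a_i(z)-\pi_ia_i(z)\|\leq C^\ell R^{-\ell}\delta^{1/2}.
\end{equation}
The first bound follows from \eqref{E:abound}, since $\Omega_i$ has measure at most $Cm^{-N}$. For the second, apply Lemma~\ref{L:taylor} to $\overline{a(z,\cdot)}$ at $p_i$, with $J=R\ell$. On $\Omega_i$ the factor in that lemma is at most $(2000/R)^{R\ell}\leq R^{-\ell}$.

Next let $T_i=T^\ell_{p_i}F_q$. Its values lie in a subspace $W_i\subset\C^{N'}$ of dimension at most $(2\ell)^N$, namely the span of its coefficients. Applying Lemma~\ref{L:taylor} to each $G_r$, $r<q$, we find
\begin{equation}\label{E:old}
|F_q(\zeta)-T_i(\zeta)|\leq C^\ell\sum_{r<q}\delta_r^{1/2}\big(m_r\varrho(\zeta,p_i)\big)^\ell\leq C^\ell R^{s-\ell}\delta^{1/2}\omega(\zeta,p_i)^\ell .
\end{equation}

\emph{Step 3: passing to $\C^{N'}$.}
Choose complex linear isometries $U_i:V_i\to\C^{N'}$, one after another, so that
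\[
U_iV_i\perp W_i,\qquad U_iV_i\perp U_jV_j\quad\text{if }i\neq j\text{ and }\omega(p_i,p_j)\leq R .
\]
This is possible if $N'\geq(2\ell)^N+CR^N(2R\ell)^N$, a condition that does not depend on $q$. Define
\[
G(z)=G_q(z)=\sum_iU_i\pi_ia_i(z).
\]
This is a holomorphic polynomial map with degrees in $[D,5D]$. By \eqref{E:sum} and \eqref{E:ai}, $|G|\leq C^\ell\delta^{1/2}$. This estimate does not use (b) for smaller indices, so its constant is the same at every stage.

\emph{Step 4: the new error.}
Since $U_iV_i\perp W_i$, we have
\[
\br{G(z),F_q(\zeta)}=\sum_i\br{U_i\pi_ia_i(z),F_q(\zeta)-T_i(\zeta)}.
\]
By \eqref{E:omega} and \eqref{E:sum}--\eqref{E:old},
\begin{equation}\label{E:cross}
|\br{G(z),F_q(\zeta)}|\leq C^\ell R^{s-\ell}\delta\,\omega(z,\zeta)^\ell .
\end{equation}
The other orthogonality condition shows that $A(z,\zeta)-\br{G(z),G(\zeta)}$ equals
\[
\sum_i\br{a_i(z)-\pi_ia_i(z),a_i(\zeta)}-\sum_{\omega(p_i,p_j)>R}\br{U_i\pi_ia_i(z),U_j\pi_ja_j(\zeta)} .
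\]
The first sum is at most $C^\ell R^{-\ell}\delta$ in modulus. In the second we have $R\leq4\,\omega(z,p_i)\omega(z,\zeta)\omega(\zeta,p_j)$. So each of its terms is bounded by
\[
C^\ell R^{-\ell}\delta\,\omega(z,\zeta)^\ell\,\omega(z,p_i)^{-2\ell}\omega(\zeta,p_j)^{-2\ell}.
\]
Summing by \eqref{E:sum}, we obtain
\begin{equation}\label{E:compress}
|A(z,\zeta)-\br{G(z),G(\zeta)}|\leq C^\ell R^{-\ell}\delta\,\omega(z,\zeta)^\ell .
\end{equation}
Now set
\[
K_{q+1}(z,\zeta)=A(z,\zeta)-\br{G(z),G(\zeta)}-Q(z,\zeta)-2\br{G(z),F_q(\zeta)}.
\]
Its degree in each variable is at most $5D\leq D_{q+1}$, and \eqref{E:square} gives the identity in (a) for $q+1$. Each of $R^{-\ell}$, $\eps^2$ and $R^{s-\ell}$ is at most $R^{-2\ell/3}$. Thus \eqref{E:square}, \eqref{E:cross} and \eqref{E:compress} give
\[
|K_{q+1}|\leq3C_0^\ell R^{-2\ell/3}\delta\,\omega^\ell,
\]
where $C_0$ is the largest of their constants and depends only on $N$. Fix $R\geq(3C_0)^6$. Since $2s\leq\ell/6$,
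\[
3C_0^\ell R^{-2\ell/3}\leq R^{-\ell/2}\leq\eps R^{-2s}.
\]
As $\omega_q\leq\omega_{q+1}$, this proves (a) for $q+1$. Finally, \eqref{E:square} and \eqref{E:compress} give $|G|^2\geq\delta'-2\eps\delta\geq\delta/4$, which completes (b).
\end{proof}

Since $R$ depends only on $N$ and $\ell\leq Cs$, the claim applies whenever $N'\geq C_Ns^N$. Let $F=\sum_qG_q$. By \eqref{E:growth} and Cauchy's estimates, the $C^j$ norm of $G_q$ on the closed ball is $O(R^{q(j-s)})$ as $q\to\infty$. So $F$ is holomorphic in the ball and of class $C^s$ on its closure. By (a), $|F|=1$ on $S$. Since $F(0)=0$, the map $F:\B^N\to\B^{N'}$ is proper.

Choose a Schwartz function $u$ on $\R$ such that $\int u(t)e^{i\xi t}dt$ equals $1$ for $\xi\in[1,5]$ and vanishes for $\xi\notin[1/2,6]$. All moments of $u$ are zero, and by (b),
\[
G_q(z)=\int_\R F(e^{it/D_q}z)\,u(t)\,dt,\qquad z\in S.
\]
Suppose that $F|_S$ is $C^{s'}$ near $z$. Subtracting the Taylor polynomial of $t\mapsto F(e^{it}z)$ at $0$ gives $G_q(z)=O(R^{-qs'})$. But $|G_q(z)|\geq\frac12R^{-qs}$, so $s'\leq s$. A rational map is smooth on a dense open subset of $S$, so $F$ is not rational.\qed

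\section{Proof of Theorem~\ref{T:point}}\label{S:point}

We construct a holomorphic map $f$ which is singular at one boundary point although $|f|^2$ is smooth on $S$. Let $o=(1,0,\dots,0)$. Let $\mathcal F$ be the space of holomorphic maps $\B^N\to\C^N$ which are smooth on the closed ball and vanish to infinite order at $o$. For $p\in S$ and $\eps>0$, let $\Delta_{p,\eps}g$ be the finite difference of order $k+1$ of $u\mapsto g(e^{i\eps u}p)$ at the nodes $u=0,\dots,k+1$.

\begin{cl}\label{cl:bump}
Fix $f\in\mathcal F$ and an integer $m\geq1$. For small $\delta>0$ let $\eps=\delta^{4m}$, and choose $p\in S$ with $p_1=1-\delta$. There are maps $g=g_\delta\in\mathcal F$ such that
\[
\|g\|_{C^k(S)},\qquad\|g\|_{C^m(S\cap\{\varrho(\cdot,p)\geq\delta\})},\qquad\big\||f+g|^2-|f|^2\big\|_{C^m(S)}
\]
tend to zero with $\delta$, while $|\Delta_{p,\eps}(f+g)|\geq c\,\eps^{k+1/2}$ for small $\delta$. Here $c>0$ depends only on $k$.
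\end{cl}

\begin{proof}
Let $\Phi$ be the involutive automorphism of the ball exchanging $0$ and $a=(1-\eps)p$ (see \cite[Section 2.2]{Ru}). Put
\[
\lambda(z)=\exp\Big(-\sqrt{\delta/(1-z_1)}\Big),\qquad g=\eps^{k+1/2}\lambda\Phi\in\mathcal F.
\]
All derivatives of $\exp(-\tau^{-1/2})$ are bounded in the right half plane. So the derivatives of $\lambda$ of order $j$ are $O(\delta^{-j})$. The map $\Phi$ is an affine map with bounded coefficients divided by $1-\br{z,a}$, and $|\Phi|\leq1$. Hence its derivatives of order $j$ are $O(|1-\br{z,a}|^{-j})$. Also $|1-\br{z,a}|\geq\max(\eps,\varrho(z,p)/2)$. The first two norms in the claim are therefore $O(\eps^{1/2})$ and $O(\eps^{1/2}\delta^{-m})$.

On $S$ we have $|\Phi|=1$, so $|g|^2=\eps^{2k+1}|\lambda|^2$ tends to zero in $C^m(S)$. The term $\br{g,f}$ tends to zero in $C^m$ where $\varrho(\cdot,p)\geq\delta$, by what we have just shown. Elsewhere $\varrho(\cdot,o)\leq4\delta$. There all derivatives of $f$ vanish faster than any power of $\delta$, and those of $g$ grow at most like a power of $1/\delta$. This settles the third norm.

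Finally, $\Phi(\tau p)=p\,(1-\eps-\tau)/(1-(1-\eps)\tau)$, so
\[
\eps^{-k-1/2}g(e^{i\eps u}p)\longrightarrow-e^{-1}\,\frac{1+iu}{1-iu}\,o\qquad(\delta\to0).
\]
The difference of order $k+1$ of this limit is not zero, while $\Delta_{p,\eps}f=O(\eps^{k+1})$.
\end{proof}

Starting from $f_0=0$, apply the claim for $m=1,2,\dots$ to obtain $f_m=f_{m-1}+g_m$, with parameters $\delta_m$, $\eps_m$ and points $p^m$. Take $\delta_m\leq2^{-m}$ so small that the three norms are at most $2^{-m}$ and that $\sup_S|g_m|\leq2^{-m}\eps_j^{k+1}$ for all $j<m$.

The limit $f$ is a CR map of class $C^k$ on $S$, it is smooth off $o$, and $|f|^2$ is smooth on all of $S$. Moreover,
\[
|\Delta_{p^m,\eps_m}f|\geq c\,\eps_m^{k+1/2}-O(\eps_m^{k+1}),\qquad p^m\to o.
\]
So $f$ is not $C^{k+1}$ near $o$.

Extend $|f|^2$ from $S$ to a real smooth function $v$ with compact support in $\C^N$. For small $t>0$,
\[
M'=\{(z,\zeta)\in\C^N\times\C^{N'-N}:|z|^2+|\zeta|^2-t^2v(z)=1\}
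\]
is a compact smooth hypersurface whose defining function has positive definite real Hessian. The map $z\mapsto(z,tf(z),0)$ embeds $S$ in $M'$ and has the required properties.\qed

\end{document}
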